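\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{teor}{Theorem}[section]
\newtheorem{cor}[teor]{Corollary}
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\vol}{{\rm vol}_g}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Sobolev rigidity without curvature bounds]{Sobolev inequalities of arbitrary order and Euclidean rigidity without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be an $n$-dimensional complete Riemannian manifold, subject to no curvature condition, and let $0<s<n/2$. We prove that if $(M,g)$ supports the Sobolev inequality of order $s$ with constant $C$, then its upper asymptotic volume ratio is at least $(K_s/C)^{n/2s}$, where $K_s$ is the optimal Euclidean constant. If $C\le(1+\eps)K_s$ and all balls have at most $1+\eps$ times the Euclidean volume, with $\eps=\eps(n,s)$, then $M$ is diffeomorphic to $\R^n$; for $\eps=0$ it is isometric to $\R^n$. The same holds when the Sobolev inequality is replaced by an on-diagonal upper bound for the heat kernel. A local version yields a diffeomorphism finiteness theorem. The proofs carry radial functions from $\R^n$ to $M$ by means of the wave equation, and never differentiate the distance function.
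\end{abstract}

\maketitle

\section{Introduction}

Among manifolds with nonnegative Ricci curvature, Euclidean space can be recognized from its Sobolev constant. Let $(M,g)$ be such a manifold, complete and of dimension $n\ge3$, and suppose that
$$
\Big(\int_M|u|^{\frac{2n}{n-2}}\dd v_g\Big)^{\frac{n-2}{n}}\le C\int_M|\nabla_gu|^2\dd v_g,\quad \forall u\in C_0^\infty(M).
$$
Ledoux \cite{Ledoux} proved that $C$ can equal the optimal Euclidean constant $K_1$ only if $M$ is isometric to $\R^n$. In general the asymptotic volume ratio of $M$ is at least $(K_1/C)^{n/2}$, see do Carmo and Xia \cite{CarmoXia}; equality holds for the best $C$, see Balogh and Krist\'aly \cite{BalK} and Brendle \cite{Brendle}. If $C$ is close to $K_1$, the theorems of Perelman \cite{Perelman}, Colding \cite{Colding} and Cheeger and Colding \cite{CC} then show that $M$ is contractible, close to $\R^n$ at every scale, and diffeomorphic to $\R^n$.

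Higher-order inequalities present a new obstacle. The natural test functions depend on the distance $\rho$ from a point, and their Laplacians involve $\Delta_g\rho$, which Ricci curvature controls from one side only. Barbosa and Krist\'aly \cite{BK} obtained the volume estimate, and hence rigidity, for the second-order inequality under two further hypotheses: $\rho\Delta_g\rho\ge n-5$, and $C$ is at most $\frac{n+2}{n-2}$ times the Euclidean constant. They asked whether these hypotheses can be removed, and whether there is a theory for orders $k\ge3$.

We answer these questions, and show that the curvature assumption can be removed as well. The volume estimate holds on every complete manifold. For rigidity and topological stability, the only consequence of ${\rm Ric}\ge0$ that is needed is Bishop's upper bound on the volume of balls.

Let $(M,g)$ be a connected complete Riemannian manifold of dimension $n\ge2$. We write $L=-\Delta_g$, $p_t$ for the heat kernel, $B(x,r)$ for geodesic balls, $B_r$ for the ball of radius $r$ about $0\in\R^n$, and $\omega_n=|B_1|$. Fix a real number $s\in(0,n/2)$ and put $q=\frac{2n}{n-2s}$. The \emph{Sobolev inequality of order $s$} is
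$$
\Big(\int_M|u|^{q}\dd v_g\Big)^{2/q}\le C\int_M|L^{s/2}u|^2\dd v_g,\quad\forall u\in C_0^\infty(M).\eqno{({\bf SI})^s_C}
$$
For $s=2$ the last integral is $\int_M(\Delta_gu)^2\dd v_g$, and for integer $s$ this is the inequality considered in \cite[Section 3]{BK}. By Lieb \cite{Lieb}, the optimal constant in $\R^n$ is
$$
K_s=(4\pi)^{-s}\,\frac{\Gamma(\frac n2-s)}{\Gamma(\frac n2+s)}\left(\frac{\Gamma(n)}{\Gamma(\frac n2)}\right)^{2s/n},
$$
and $(1+|y|^2)^{s-n/2}$ is an extremal function. Our first result is the following.

\begin{teor}\label{thm-volume}
Let $(M,g)$ be an $n$-dimensional complete Riemannian manifold, $o\in M$, and
$$
\theta=\limsup_{r\to\infty}\frac{\vol[B(o,r)]}{\omega_nr^n}.
$$
\begin{itemize}
\item[(i)] If $(M,g)$ supports $({\bf SI})^s_C$, then $\theta\ge(K_s/C)^{\frac n{2s}}$.
\item[(ii)] If $\theta$ and $\kappa=\limsup_{t\to\infty}(4\pi t)^{n/2}p_t(o,o)$ are finite, then $\kappa\theta\ge1$.
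\end{itemize}
\end{teor}

\begin{remark}
Both estimates are equalities on $\R^n$. If ${\rm Ric}\ge0$, then (i) and the Bishop--Gromov theorem give
$$
\vol[B(x,r)]\ge(K_s/C)^{\frac n{2s}}\omega_nr^n\quad\text{for all }x\in M,\ r>0,
$$
for every order $s$ and every $C$. This settles the three questions in \cite[Section 3]{BK}. For $s=1$, and when the upper limit is a limit, (i) is due to Carron \cite{Carron}; Krist\'aly \cite{Kristaly} extended it to many first-order inequalities on metric measure spaces. These arguments rest on $|\nabla_g\rho|\le1$, which has no counterpart of higher order. For (ii), estimates with non-sharp constants go back to Coulhon and Grigor'yan \cite{CG}, and equality holds if ${\rm Ric}\ge0$ and $\theta>0$, by Li \cite{Li}.
\end{remark}

To state the main result, we consider the \emph{Bishop inequality} and the \emph{on-diagonal heat kernel bound}
$$
\vol[B(x,r)]\le\Theta\,\omega_nr^n,\quad\forall x\in M,\ r>0,\eqno{({\bf BI})_\Theta}
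$$
$$
p_t(x,x)\le\Theta\,(4\pi t)^{-n/2},\quad\forall x\in M,\ t>0.\eqno{({\bf HK})_\Theta}
$$

\begin{teor}\label{thm-main}
There is $\eps=\eps(n,s)>0$ such that the following holds for every $n$-dimensional complete Riemannian manifold $(M,g)$.
\begin{itemize}
\item[(i)] If $(M,g)$ satisfies $({\bf BI})_{1+\eps}$ and either $({\bf SI})^s_{(1+\eps)K_s}$ or $({\bf HK})_{1+\eps}$, then $M$ is diffeomorphic to $\R^n$.
\item[(ii)] If $(M,g)$ satisfies $({\bf BI})_{1}$ and either $({\bf SI})^s_{K_s}$ or $({\bf HK})_{1}$, then $(M,g)$ is isometric to $\R^n$.
\end{itemize}
\end{teor}

For $n\ge3$, manifolds with ${\rm Ric}\ge0$ and almost maximal volume growth satisfy the hypotheses of (i) with $s=1$, by \cite{BalK}. So the theorems of Ledoux, Perelman and Cheeger--Colding quoted above are special cases. The hypotheses imply no curvature bound, and neither of them can be dropped; see Section \ref{sec-final}. Theorem \ref{thm-main} comes from a local statement, which is a curvature-free analogue of Colding's theorem \cite{Colding}.

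\begin{teor}\label{thm-local}
For every $\delta>0$ there is $\eps=\eps(n,s,\delta)>0$ with the following property. Let $(M,g)$ be an $n$-dimensional complete Riemannian manifold, $o\in M$ and $R>0$. Assume that $\vol[B(x,r)]\le(1+\eps)\omega_nr^n$ for $x\in B(o,R)$ and $r\le R$, and that one of the following holds:
\begin{itemize}
\item[(S)] the inequality in $({\bf SI})^s_{(1+\eps)K_s}$ holds for all $u\in C_0^\infty(B(o,R))$;
\item[(H)] $p_t(x,x)\le(1+\eps)(4\pi t)^{-n/2}$ for $x\in B(o,R)$ and $t\le R^2$.
\end{itemize}
Then, for every $0<r\le\eps R$,
$$
d_{GH}(B(o,r),B_r)\le\delta r,\qquad \vol[B(o,r)]\ge(1-\delta)\omega_nr^n,\qquad \big|(4\pi r^2)^{n/2}p_{r^2}(o,o)-1\big|\le\delta .
$$
\end{teor}

\begin{cor}\label{cor-finite}
There is $\eps=\eps(n,s)>0$ such that, for all $\beta,D,r_0>0$, there are only finitely many diffeomorphism types of closed $n$-dimensional Riemannian manifolds with diameter at most $D$ which satisfy $\vol[B(x,r)]\le(1+\eps)\omega_nr^n$ for all $x$ and all $r\le r_0$, and
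$$
\|u\|_q^2\le(1+\eps)K_s\|L^{s/2}u\|_2^2+\beta\|u\|_2^2,\quad\forall u\in C^\infty(M).
$$
\end{cor}

Two earlier results are close to Theorem \ref{thm-local}. Neumayer \cite{Neumayer} obtained Gromov--Hausdorff closeness, and also $W^{1,p}$ closeness, from an upper volume bound together with almost Euclidean lower bounds on scalar curvature and on Perelman's entropy. Carron and Tewodrose \cite{CT} obtained it on Dirichlet spaces, assuming almost sharp Gaussian bounds for $p_t(x,y)$ from above and from below, for all $x$ and $y$. Like them, we pass to topology through the intrinsic Reifenberg theorem of \cite{CC}.

The method is as follows. Instead of composing a radial function $f$ on $\R^n$ with $\rho$, we use $\hat f(\sqrt L)\delta_x$. This operation respects the Laplacian exactly and, by finite propagation speed, does not enlarge supports. It is not an $L^2$ isometry, but it is a multiple of one on average over scales. For the Euclidean optimizer, the resulting deficit is the derivative of a bounded function of the scale. Since the deficit is nonnegative, this function is monotone, and it takes the place of the Bishop--Gromov ratio. The use of finite propagation speed in functional calculus is due to Cheeger, Gromov and Taylor \cite{CGT}. Reading off volumes by testing waves against constants is an idea familiar from the boundary control method \cite{Belishev}.

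\section{Proof of Theorems \ref{thm-volume}--\ref{thm-local}}

We write $d_x=d(x,\cdot)$ and $V_x(r)=\vol[B(x,r)]$, and identify a radial function on $\R^n$ with its profile. Constants implied by $\lesssim$ depend only on $n$ and $s$, unless indicated by a subscript. We divide the argument into eight steps.

\medskip
{\bf Step 1.} {\it Transplantation of radial functions.}
Fix $x\in M$. Let $\sigma_x$ be the measure on $[0,\infty)$ obtained by multiplying the spectral measure of the vector $p_1(x,\cdot)$ with respect to $\sqrt L$ by $e^{2\lambda^2}$. Then
$$
S_x\varphi=(\varphi e^{\lambda^2})(\sqrt L)\,p_1(x,\cdot)
$$
defines an isometry $S_x:L^2(\sigma_x)\to L^2(M)$, which intertwines multiplication by $\lambda$ with $\sqrt L$. We have $S_x(e^{-t\lambda^2})=p_t(x,\cdot)$, as one sees by applying the injective operator $e^{-L}$. Hence
\begin{equation}\label{heat-sigma}
p_t(x,x)=\int e^{-t\lambda^2}\dd\sigma_x,\qquad \sigma_x([0,\lambda])\le e\,p_{\lambda^{-2}}(x,x).
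\end{equation}
In particular $\sigma_x([0,\lambda])=O(\lambda^n)$ as $\lambda\to\infty$. If $\varphi\in L^2(\sigma_x)$ is bounded and $v\in C_0^\infty(M)$, then
\begin{equation}\label{kernel}
\langle S_x\varphi,v\rangle=(\varphi(\sqrt L)v)(x).
\end{equation}
Indeed, this is clear for $e^{-t\lambda^2}\varphi$, and we may let $t\to0$ by elliptic regularity, because $\varphi(\sqrt L)v$ lies in the domain of every power of $L$.

For a radial function $f\in L^1(\R^n)$ put $\hat f(\lambda)=\int_{\R^n}f(y)\cos(\lambda y_1)\dd y$ and, when $\hat f\in L^2(\sigma_x)$,
$$
T_xf=S_x\hat f .
$$
In $\R^n$ the measure $\sigma_x$ is ${\rm d}\sigma_0=(2\pi)^{-n}n\omega_n\lambda^{n-1}\dd\lambda$, and Plancherel's formula reads $\|f\|_2^2=\int\hat f^2\dd\sigma_0$. We shall use the standard estimate
\begin{equation}\label{bessel}
|\widehat{\one_{B_r}}(\lambda)|\lesssim r^n(1+r\lambda)^{-\frac{n+1}2}.
\end{equation}

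Let $f=h\one_{B_r}$, with $h$ smooth and radial. Since $f=h(r)\one_{B_r}-\int_0^rh'(t)\one_{B_t}\dd t$, we have $\hat f=O(\lambda^{-(n+1)/2})$, so $T_xf$ is defined. We claim that
\begin{equation}\label{support}
T_xf=0\ \text{ a.e. outside }B(x,r),\qquad\int_MT_xf\dd v_g=\int_{\R^n}f\dd y .
\end{equation}
By (\ref{kernel}), $\langle T_xf,v\rangle=\int f(y)\,(\cos(y_1\sqrt L)v)(x)\dd y$. If $v$ is constant near $\overline{B(x,r)}$, then finite propagation speed \cite{CGT} gives $(\cos(t\sqrt L)v)(x)=v(x)$ for $|t|\le r$. Taking this constant to be $0$ and then $1$ proves (\ref{support}), geodesic spheres being null sets. If $f\in C_0^\infty(B_r)$, then $\hat f$ decays rapidly, so
\begin{equation}\label{energy}
T_xf\in C_0^\infty(B(x,r)),\qquad\|L^{s/2}T_xf\|_2^2=\int\lambda^{2s}\hat f^2\dd\sigma_x .
\end{equation}
Finally, (\ref{support}) for $f=\one_{B_r}$ and the Cauchy--Schwarz inequality give
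\begin{gather}
(\omega_nr^n)^2\le V_x(r)\int\widehat{\one_{B_r}}^{\,2}\dd\sigma_x,\label{christoffel}\\
\|T_x\one_{B_r}-\one_{B(x,r)}\|_2^2=\int\widehat{\one_{B_r}}^{\,2}\dd\sigma_x-2\omega_nr^n+V_x(r).\label{defect}
\end{gather}

\medskip
{\bf Step 2.} {\it A non-sharp heat kernel bound.}
Suppose that the inequality in $({\bf SI})^s_C$ holds for $u\in C_0^\infty(B(x,R))$, where $0<R\le\infty$. We claim that there are $\Lambda,A>0$, depending only on $n,s,C$, such that
\begin{equation}\label{apriori}
r+\Lambda V_x(r)^{1/n}\le R\quad\Longrightarrow\quad p_t(x,x)\le At^{-n/2}\ \text{ for }0<t\le r^2.
\end{equation}
Fix an even $\eta\in C_0^\infty((-1,1))$ of integral one. Let $\Omega\subset B(x,r)$ be open, $v\in C_0^\infty(\Omega)$, and $u=\int\eta(t)\cos(\tau t\sqrt L)v\dd t$. If $r+\tau\le R$, then $u\in C_0^\infty(B(x,R))$. The Sobolev inequality and the spectral theorem give $\|u\|_q\le c_1\tau^{-s}\|v\|_2$ and $\|u-v\|_2\le c_1\tau\|\nabla_gv\|_2$, with $c_1=c_1(n,s,C)$. By H\"older's inequality on $\Omega$,
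$$
\|v\|_2\le c_1\tau^{-s}\vol[\Omega]^{s/n}\|v\|_2+c_1\tau\|\nabla_gv\|_2 .
$$
Take $\tau=\Lambda\vol[\Omega]^{1/n}$ with $\Lambda=(2c_1)^{1/s}$. We obtain the Faber--Krahn inequality $\lambda_1(\Omega)\ge c_2\vol[\Omega]^{-2/n}$ in $B(x,r)$. By the parabolic mean value inequality \cite[Theorem 15.1]{Grigoryan}, it implies $|(e^{-tL}v)(x)|^2\le c_3t^{-n/2}\|v\|_2^2$ for all $v\in L^2(M)$ and $t\le r^2$. Since $p_{2t}(x,x)=\|p_t(x,\cdot)\|_2^2$, (\ref{apriori}) follows.

\medskip
{\bf Step 3.} {\it Limit spectral measures.}
Fix $A,\theta,\kappa>0$ and one of the two alternatives (S), (H). For $0<\eps<1$, let $\cC_\eps$ be the class of complete pointed $n$-manifolds $(M,g,x)$ such that
\begin{itemize}
\item $p_t(x,x)\le At^{-n/2}$ for $0<t\le\eps^{-2}$;
\item $V_x(r)\le(\theta+\eps)\omega_nr^n$ for $\eps\le r\le\eps^{-1}$;
\item in case (S), the inequality in $({\bf SI})^s_{(\kappa+\eps)K_s}$ holds on $C_0^\infty(B(x,\eps^{-1}))$;
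\item in case (H), $p_t(x,x)\le(\kappa+\eps)(4\pi t)^{-n/2}$ for $\eps^2\le t\le\eps^{-2}$.
\end{itemize}
Let $(M_i,g_i,x_i)\in\cC_{\eps_i}$ with $\eps_i\to0$. By (\ref{heat-sigma}), $\sigma_{x_i}([0,\lambda])\le eA\lambda^n$ for $\lambda\ge\eps_i$. So a subsequence converges vaguely on $[0,\infty)$ to a measure $\sigma$ with
\begin{equation}\label{growth}
\sigma([0,\lambda])\le eA\lambda^n,\quad\forall\lambda\ge0,
\end{equation}
and along this subsequence
\begin{equation}\label{conv}
\int\varphi\dd\sigma_{x_i}\to\int\varphi\dd\sigma\quad\text{if }\varphi\in C([0,\infty))\text{ and }\varphi=O(\lambda^{-n-1})\text{ at infinity}.
\end{equation}
Let $\cL$ be the set of all such limits. By a diagonal argument and (\ref{growth}), $\cL$ is vaguely compact. Define $\sigma^\ell$, for $\ell>0$, by $\int\varphi\dd\sigma^\ell=\ell^n\int\varphi(\ell\lambda)\dd\sigma(\lambda)$. Replacing $g$ by $\ell^{-2}g$ changes $\sigma_x$ into $\sigma_x^\ell$ and sends $\cC_\eps$ into $\cC_{\eps\max(\ell,1/\ell)}$ for small $\eps$. Hence $\cL$ is invariant under $\sigma\mapsto\sigma^\ell$. By (\ref{christoffel}),
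\begin{equation}\label{lower}
\int\widehat{\one_{B_1}}^{\,2}\dd\sigma\ge\frac{\omega_n}{\theta},\quad\forall\sigma\in\cL .
\end{equation}
We call a continuous function $\varphi$ on $(0,\infty)$ \emph{admissible} if $\lambda^n|\varphi(\lambda)|\le c\min(\lambda,\lambda^{-1})^\alpha$ for some $c,\alpha>0$. In this case (\ref{growth}) shows that $\sigma\mapsto\int\varphi\dd\sigma$ is bounded and continuous on $\cL$.

\begin{prop}\label{key}
Assume that $\cL\neq\emptyset$. Then $\kappa\theta^{2s/n}\ge1$ in case {\rm(S)}, and $\kappa\theta\ge1$ in case {\rm(H)}. If $\kappa=\theta=1$, then $\cL=\{\sigma_0\}$.
\end{prop}

We prove this in Step 4 for (H), and in Steps 5--7 for (S).

\medskip
{\bf Step 4.} {\it The heat kernel alternative.}
Let $\varphi_1=(4\pi)^{n/2}e^{-\lambda^2}$ and $\varphi_2=\omega_n^{-1}\widehat{\one_{B_1}}^{\,2}$, so that $\varphi_1\sigma_0$ and $\varphi_2\sigma_0$ are probability measures. For $\sigma\in\cL$ put $G_j(\tau)=\int\varphi_j\dd\sigma^{1/\tau}$. Then $G_1\le\kappa$ by (H), and $G_2\ge1/\theta$ by (\ref{lower}). By Tonelli's theorem and the substitution $\tau\mapsto\lambda/\tau$,
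$$
\int G_1\varphi_2\dd\sigma_0=\frac{n\omega_n}{(2\pi)^n}\iint\varphi_1(\lambda/\tau)\varphi_2(\tau)\frac{{\rm d}\tau}{\tau}\dd\sigma(\lambda)=\int G_2\varphi_1\dd\sigma_0 .
$$
Thus $\kappa\ge1/\theta$. If $\kappa=\theta=1$, then $G_1\equiv1$, because $G_1$ is continuous and $\varphi_2>0$ almost everywhere. Uniqueness of the Laplace transform gives $\sigma=\sigma_0$.

\medskip
{\bf Step 5.} {\it Comparison with the Euclidean optimizer.}
From now until the end of Step 7 we are in case (S). Put
$$
U(r)=(1+r^2)^{s-\frac n2},\qquad W=U^{q-2}=(1+r^2)^{-2s},\qquad w=-W',\qquad N=\int_{\R^n}U^q\dd y .
$$
Let $U_t=U\one_{B_t}$ and, for $\rho\ge1$, let $F_\rho(y)=U(y)\chi(y/\rho)$, where $\chi\in C_0^\infty(B_2)$ is radial and equal to $1$ on $B_1$.

We first estimate the Fourier transforms. Split $F_\rho$ by a dyadic partition of unity. The piece at scale $2^j$, $j\ge0$, has Fourier transform $\lesssim_m2^{2sj}(1+2^j\lambda)^{-m}$ for all $m$, uniformly in $\rho$. Therefore
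\begin{equation}\label{F-hat}
|\hat F_\rho(\lambda)|\lesssim_m\lambda^{-2s}(1+\lambda)^{-m}\quad\text{for all }m,\qquad\hat F_\rho\to\hat U\ \text{ on }(0,\infty)\text{ as }\rho\to\infty.
\end{equation}
Here $\hat U$ is continuous, and it is positive since $U$ is a positive superposition of Gaussians. Next, (\ref{bessel}) implies $\lambda^{n/2}|\widehat{\one_{B_r}}|\lesssim(1+r)^{(n+1)/2}\min(\lambda,\lambda^{-1})^{1/2}$. Write $U_t=U(t)\one_{B_t}-\int_0^tU'(r)\one_{B_r}\dd r$ and fix $\nu$ with $\max(0,2s-\frac{n-1}2)<\nu<2s$. Then
\begin{equation}\label{U-hat}
|\hat U_t|\le\|U_t\|_1\lesssim(1+t)^{2s},\qquad\lambda^n\hat U_t(\lambda)^2\lesssim(1+t)^{2\nu}\min(\lambda,\lambda^{-1}).
\end{equation}
Define
$$
a_\rho=\int_0^\rho w(t)\big(2\hat F_\rho\hat U_t-\hat U_t^2\big)\dd t,\qquad b_\rho=K_sN^{2s/n}\lambda^{2s}\hat F_\rho^2 .
$$
For fixed $\rho$, both functions satisfy the assumptions of (\ref{conv}). Since $w(t)\lesssim(1+t)^{-4s-1}$, (\ref{F-hat}) and (\ref{U-hat}) show that
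$$
\lambda^n(|a_\rho|+b_\rho)\lesssim\min(\lambda,\lambda^{-1})^{\min(1,n-2s)}
$$
uniformly in $\rho$, and that $a_\rho,b_\rho$ converge pointwise, as $\rho\to\infty$, to admissible functions $a$ and $b$, with $b>0$. Plancherel's formula gives $\int a_\rho\dd\sigma_0=\int_0^\rho w(t)\|U_t\|_2^2\dd t$, which tends to $\int WU^2\dd y=N$. Since $U$ is extremal, we also have $\int b\dd\sigma_0=N^{2s/n}\|U\|_q^2=N$. Thus
\begin{equation}\label{balance}
\int a\dd\sigma_0=\int b\dd\sigma_0 .
\end{equation}

Now let $\sigma\in\cL$ be the limit of $\sigma_i=\sigma_{x_i}$, where $(M_i,g_i,x_i)\in\cC_{\eps_i}$, and write $T_i,V_i,d_i$ for $T_{x_i},V_{x_i},d_{x_i}$. Choose $\rho_i\to\infty$ so slowly that $2\rho_i\le\eps_i^{-1}$ and
$$
\int a_{\rho_i}\dd\sigma_i\to\int a\dd\sigma,\qquad\int b_{\rho_i}\dd\sigma_i\to\int b\dd\sigma .
$$
Put
$$
u_i=T_iF_{\rho_i}\in C_0^\infty(B(x_i,2\rho_i)),\qquad e_i(t)=\|u_i\one_{B(x_i,t)}-T_iU_t\|_2 .
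$$
By (\ref{support}), $T_iU_t$ vanishes outside $B(x_i,t)$. Expanding $e_i(t)^2$, we obtain the basic identity
\begin{equation}\label{basic}
\int_{B(x_i,t)}u_i^2\dd v_{g_i}=\int\big(2\hat F_{\rho_i}\hat U_t-\hat U_t^2\big)\dd\sigma_i+e_i(t)^2 .
\end{equation}
The integral of the left-hand side against $w(t)\dd t$ over $(0,\infty)$ is $\int W(d_i)u_i^2\dd v_{g_i}$. Hence (\ref{basic}), H\"older's inequality, the Sobolev inequality and (\ref{energy}) yield
\begin{equation}\label{chain}
\begin{split}
\int a_{\rho_i}\dd\sigma_i+\int_0^{\rho_i}we_i^2\dd t&\le\int W(d_i)u_i^2\dd v_{g_i}\le N_i^{2s/n}\|u_i\|_q^2\\
&\le(\kappa+\eps_i)\Big(\frac{N_i}N\Big)^{2s/n}\int b_{\rho_i}\dd\sigma_i,
\end{split}
\end{equation}
where
\begin{equation}\label{Ni}
N_i=\int_{B(x_i,2\rho_i)}U(d_i)^q\dd v_{g_i}=\int_0^\infty V_i(\min(t,2\rho_i))\,|(U^q)'(t)|\dd t .
\end{equation}
Since $V_i(\min(t,2\rho_i))\le(\theta+\eps_i)\omega_n\max(t,\eps_i)^n$, we have $\limsup N_i\le\theta N$. We conclude that
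\begin{equation}\label{ineq}
\int a\dd\sigma\le\kappa\theta^{2s/n}\int b\dd\sigma,\quad\forall\sigma\in\cL .
\end{equation}
Note that $\int b\dd\sigma>0$, by (\ref{growth}) and (\ref{lower}).

\medskip
{\bf Step 6.} {\it The case of equality.}
We claim that if $\kappa=\theta=1$ and $\int a\dd\sigma=\int b\dd\sigma$, then $\sigma=\sigma_0$.

All the inequalities in (\ref{chain}) are now asymptotically equalities. Therefore
$$
\int_0^{\rho_i}we_i^2\dd t\to0,\qquad N_i\to N,\qquad\|u_i\|_q\to cN^{1/q}\quad\text{for some }c>0.
$$
By (\ref{Ni}) and the upper bound for $V_i$, the functions $V_i$ converge to $\omega_nt^n$ in $L^1_{\rm loc}(0,\infty)$. As they are monotone,
\begin{equation}\label{vol-conv}
V_i(t)\to\omega_nt^n,\quad\forall t>0.
\end{equation}
The asymptotic equality in H\"older's inequality and the uniform convexity of $L^{q/2}$, whose modulus does not depend on the measure, show that $u_i^2-c^2U(d_i)^2\to0$ in $L^{q/2}(B(x_i,2\rho_i))$. Put $h_i=u_i/U(d_i)$. Since $(\xi-\zeta)^2\le|\xi^2-\zeta^2|$ for $\xi,\zeta\ge0$, it follows that
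$$
\big\|\,|h_i|-c\,\big\|_{L^2(B(x_i,r))}\to0,\quad\forall r>0.
$$

Let $f\in C_0^\infty(\R^n)$ be radial and $k=-(f/U)'$. Then $f=\int_0^\infty U_t\,k(t)\dd t$, and so
$$
T_if=\int_0^\infty T_iU_t\,k(t)\dd t,\qquad h_if(d_i)=\int_0^\infty u_i\one_{B(x_i,t)}\,k(t)\dd t .
$$
The function $k$ has bounded support and $k(t)=O(t)$ at $0$, so $\int k^2/w\dd t<\infty$. By the Cauchy--Schwarz inequality, $\|T_if-h_if(d_i)\|_2\le\int|k|e_i\dd t\to0$. Consequently
\begin{equation}\label{modulus}
\big\|\,|T_if|-c|f(d_i)|\,\big\|_2\to0 .
\end{equation}
By (\ref{conv}) and (\ref{vol-conv}) this gives $\int\hat f^2\dd\sigma=c^2\|f\|_2^2=c^2\int\hat f^2\dd\sigma_0$. In view of (\ref{growth}), the identity extends to Gaussians, whence $\sigma=c^2\sigma_0$.

By (\ref{lower}), $c\ge1$. For the reverse inequality, let $\gamma(y)=(4\pi)^{-n/2}e^{-|y|^2/4}$. Then $T_i\gamma=p_1(x_i,\cdot)$ is positive, with integral at most $1$. Hence
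$$
\int_{B(x_i,r)}|T_if|\dd v_{g_i}\le1+V_i(r)^{1/2}\|\hat f-\hat\gamma\|_{L^2(\sigma_i)} .
$$
In the limit, (\ref{modulus}) gives $c\int_{B_r}|f|\dd y\le1+c(\omega_nr^n)^{1/2}\|f-\gamma\|_2$. Letting $f\to\gamma$ in $L^2$ and then $r\to\infty$, we obtain $c\le1$. The claim is proved.

\medskip
{\bf Step 7.} {\it A monotone quantity.}
By (\ref{balance}), $\int_0^\infty(b-a)(\tau)\tau^{n-1}\dd\tau=0$. Therefore
$$
\psi(\lambda)=\lambda^{-n}\int_0^\lambda(b-a)(\tau)\tau^{n-1}\dd\tau
$$
is admissible. The functionals $\cD(\sigma)=\int(b-a)\dd\sigma$ and $\cE(\sigma)=\int\psi\dd\sigma$ are thus bounded and continuous on $\cL$, and Fubini's theorem gives
\begin{equation}\label{monotone}
\cE(\sigma^{\ell_2})-\cE(\sigma^{\ell_1})=\int_{\ell_1}^{\ell_2}\cD(\sigma^\ell)\frac{{\rm d}\ell}{\ell},\qquad0<\ell_1<\ell_2 .
\end{equation}

Suppose that $\kappa\theta^{2s/n}<1$. By (\ref{ineq}) and the compactness of $\cL$, the functional $\cD$ has a positive lower bound on $\cL$. This contradicts (\ref{monotone}), since $\cE$ is bounded. Hence $\kappa\theta^{2s/n}\ge1$.

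Now let $\kappa=\theta=1$ and $\sigma\in\cL$. Then $\cD\ge0$ on $\cL$, so $\ell\mapsto\cE(\sigma^\ell)$ is nondecreasing and bounded. By (\ref{monotone}), $\cD(\sigma^\ell)\to0$ along some sequence $\ell\to0$ and along some sequence $\ell\to\infty$. Along subsequences of these, $\sigma^\ell$ converges to an element of $\cL$ with $\cD=0$, which is $\sigma_0$ by Step 6. So $\cE(\sigma^\ell)$ has the same limit $\cE(\sigma_0)$ at both ends, and is therefore constant. By (\ref{monotone}) and continuity, $\cD(\sigma)=0$. A second application of Step 6 gives $\sigma=\sigma_0$, which completes the proof of Proposition \ref{key}.

\medskip
{\bf Step 8.} {\it From the spectrum to the metric.}
Let $\kappa=\theta=1$, in either alternative. Suppose that $\eps_i\to0$ and that $(M_i,g_i,x)\in\cC_{\eps_i}$ for every $x\in B(o_i,\eps_i^{-1})$. We claim that $(M_i,g_i,o_i)\to(\R^n,0)$ in the pointed Gromov--Hausdorff sense.

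By Proposition \ref{key}, $\sigma_{x_i}\to\sigma_0$ for any choice of $x_i\in B(o_i,\eps_i^{-1})$. Then (\ref{christoffel}) and the upper volume bound give $V_{x_i}(r)\to\omega_nr^n$, and (\ref{defect}) gives $\|T_{x_i}\one_{B_r}-\one_{B(x_i,r)}\|_2\to0$. A radial $f\in C_0^\infty(\R^n)$ equals $-\int_0^\infty f'(r)\one_{B_r}\dd r$, and by (\ref{bessel}) we may apply dominated convergence. As the points $x_i$ are arbitrary, we obtain
\begin{equation}\label{uniform}
V_x(r)\to\omega_nr^n,\qquad\|T_xf-f(d_x)\|_2\to0,\qquad\text{uniformly for }x\in B(o_i,\eps_i^{-1}),
\end{equation}
for every fixed $r$ and $f$. By Gromov's precompactness theorem, any subsequence has a further subsequence along which $(M_i,o_i)$ converges to a proper geodesic space $(X,d)$, and the volume measures converge to a measure $\mu$ with
\begin{equation}\label{mu}
\mu(B(z,r))=\omega_nr^n,\quad\forall z\in X,\ r>0 .
\end{equation}

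Let $f\in C_0^\infty(\R^n)$ be radial with $\hat f\ge0$. Let $z_1,\dots,z_m\in X$ and $\xi_1,\dots,\xi_m\in\R$, and choose $x_{j,i}\in M_i$ converging to $z_j$. Fix $\tau>0$ and put $v_i=\sum_j\xi_j\eta_{j,i}$, where $\eta_{j,i}\in C_0^\infty(B(x_{j,i},\tau))$ has integral one and $0\le\eta_{j,i}\le2/V_{x_{j,i}}(\tau)$. The $v_i$ are bounded in $L^1$ and in $L^2$. By (\ref{kernel}) and (\ref{uniform}),
$$
0\le\langle\hat f(\sqrt L)v_i,v_i\rangle=\iint f(d(x,y))v_i(x)v_i(y)\dd v_{g_i}(x)\dd v_{g_i}(y)+o(1).
$$
Letting $i\to\infty$ and then $\tau\to0$, we find that $\sum_{j,l}\xi_j\xi_lf(d(z_j,z_l))\ge0$. Every Gaussian is a uniform limit of such functions $f$: take $f=h*h$, with $h$ a truncated Gaussian. So $e^{-td^2}$ is a positive definite kernel on $X$ for all $t>0$. By Schoenberg's theorem \cite{Schoenberg}, $X$ embeds isometrically in a Hilbert space. Being complete and geodesic, it is a closed convex subset.

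By (\ref{mu}), the maximal number of $\tau$-separated points in a unit ball of $X$ is comparable to $\tau^{-n}$ as $\tau\to0$. Hence the affine hull of $X$ has dimension $n$, and we may regard $X$ as a closed convex set in $\R^n$ with nonempty interior. Again by (\ref{mu}), every Euclidean ball of radius $r$ has $\mu$-measure at most $\omega_n(2r)^n$. So $\mu$ is absolutely continuous, and its density is $1$ in the interior of $X$. Thus $\mu$ is the restriction of Lebesgue measure to $X$. A ball centered at a boundary point of $X$ would then have measure at most $\omega_nr^n/2$. Therefore $X=\R^n$, as claimed.

\medskip
{\it Proof of Theorem \ref{thm-volume}.} We may assume that $\theta<\infty$. Let $\theta'>\theta$.

(i) By (\ref{apriori}) with $R=\infty$, we have $p_t(o,o)\le At^{-n/2}$ for all $t>0$. This bound and $({\bf SI})^s_C$ are scale invariant. So, for each $\eps$ and all large $\ell$, $(M,\ell^{-2}g,o)$ belongs to the class $\cC_\eps$ of type (S) with parameters $A$, $\theta'$, $C/K_s$. Proposition \ref{key} gives $(C/K_s)(\theta')^{2s/n}\ge1$, and we let $\theta'\to\theta$.

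(ii) Here $A=\sup_{t>0}t^{n/2}p_t(o,o)$ is finite. The same argument applies to the classes of type (H), with parameters $A$, $\theta'$ and any $\kappa'>\kappa$. \hfill$\square$

\medskip
{\it Proof of Theorem \ref{thm-local}.} Suppose that for some $\delta$ there are counterexamples $(M_i,g_i,o_i)$ with $\eps_i\to0$. We may assume that they satisfy the same alternative and, after rescaling, that $r_i=1$ and $R_i\ge\eps_i^{-1}$. In case (S), apply (\ref{apriori}) with $C=2K_s$ in the balls $B(x,R_i/2)$, for $x\in B(o_i,R_i/2)$. By the volume bound, it gives $p_t(x,x)\le At^{-n/2}$ for $t\le(cR_i)^2$, where $A$ and $c\le1/2$ depend only on $n$ and $s$. In case (H) this bound is part of the hypothesis. Thus $(M_i,g_i,x)\in\cC_{\eps_i/c}$, with $\kappa=\theta=1$, for all $x\in B(o_i,c/\eps_i)$. By Step 8 and (\ref{conv}),
$$
d_{GH}(B(o_i,1),B_1)\to0,\qquad V_{o_i}(1)\to\omega_n,\qquad p_1(o_i,o_i)\to(4\pi)^{-n/2},
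$$
a contradiction. \hfill$\square$

\medskip
We now recall the intrinsic Reifenberg theorem of Cheeger and Colding \cite[Theorems A.1.1 and A.1.3]{CC}, which involves no curvature. Say that a complete Riemannian $n$-manifold is \emph{$\delta$-flat up to scale $R$} if $d_{GH}(B(x,r),B_r)\le\delta r$ for all $x$ and all $r\le R$. There is $\delta_0=\delta_0(n)>0$ such that:
\begin{itemize}
\item[(R1)] if $M$ is $\delta_0$-flat up to scale $R$, then every ball $B(o,R/2)$ is contained in the image of a smooth embedding of $B_R$;
\item[(R2)] two closed manifolds which are $\delta_0$-flat up to scale $R$, and whose Gromov--Hausdorff distance is less than $\delta_0R$, are diffeomorphic.
\end{itemize}
Let $\eps_0=\eps(n,s,\delta_0)$ be given by Theorem \ref{thm-local}; we may assume that $\delta_0\le1/2$ and $\eps_0\le1$.

\medskip
{\it Proof of Theorem \ref{thm-main}.} (i) Take $\eps=\eps_0$. Theorem \ref{thm-local} applies for every $o$ and $R$, so $M$ is $\delta_0$-flat up to every scale. By (R1), each compact subset of $M$ lies in an open set diffeomorphic to $\R^n$. By the Brown--Stallings lemma \cite[Lemma 3, p.~168]{Milnor}, such a manifold is diffeomorphic to $\R^n$.

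(ii) By (\ref{apriori}) or by $({\bf HK})_1$, there is $A$ such that $(M,g,x)\in\cC_\eps$, with $\kappa=\theta=1$, for all $x$ and $\eps$. Step 8, applied to the constant sequence, shows that $M$ is isometric to $\R^n$. \hfill$\square$

\medskip
{\it Proof of Corollary \ref{cor-finite}.} Take $\eps=\eps_0/3$, and choose $R\le r_0$ with $\beta(2\omega_nR^n)^{2s/n}\le\eps$. If $u$ is supported in a ball of radius $R$, H\"older's inequality gives $\beta\|u\|_2^2\le\eps\|u\|_q^2$. Since $\frac{1+\eps}{1-\eps}\le1+\eps_0$, alternative (S) of Theorem \ref{thm-local} holds at every point. So all manifolds in the class are $\delta_0$-flat up to scale $\eps_0R$, and their balls of radius $r\le\eps_0R$ have volume between $\omega_nr^n/2$ and $2\omega_nr^n$. Together with the diameter bound, this makes the class precompact in the Gromov--Hausdorff topology. The conclusion follows from (R2). \hfill$\square$

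\section{Final remarks}\label{sec-final}

(a) Both hypotheses of Theorem \ref{thm-main} are needed. The flat cylinder $\mathbb S^1\times\R^{n-1}$ satisfies $({\bf BI})_1$. For $n\ge3$, the catenoid in $\R^{n+1}$ satisfies the Euclidean isoperimetric inequality by \cite{BrendleMin}, and hence $({\bf SI})^1_{K_1}$.

Nor is it enough, in part (ii), to bound the volume growth at infinity. Let $g_0$ be the Euclidean metric on $\R^n$, $n\ge3$, and let $g=\phi^{4/(n-2)}g_0$, where $\phi>0$ tends to $1$ at infinity and $\Delta\phi\ge0$ is compactly supported and not identically zero. Then $g$ is not flat and $\theta=1$. Yet $({\bf SI})^1_{K_1}$ holds, because $\|u\|_{L^q(g)}=\|\phi u\|_{L^q(g_0)}$ and $\int|\nabla_gu|^2\dd v_g\ge\int|\nabla(\phi u)|^2\dd y$.

\smallskip
(b) No curvature bound is hidden in the hypotheses. Any smooth metric on $\R^n$ which is uniformly close enough to $g_0$ satisfies $({\bf BI})_{1+\eps}$ and $({\bf SI})^1_{(1+\eps)K_1}$, and its curvature may be unbounded in both directions.

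\smallskip
(c) In the borderline case, the Laplacian condition of \cite{BK} is a conclusion. Suppose that $({\bf SI})^s_{K_s}$ holds and that $V_o(r)\le\omega_nr^n$ for all $r$, at a \emph{single} point $o$. By Proposition \ref{key}, $\sigma_o=\sigma_0$. As in Step 8, $T_of=f(d_o)$ for every radial $f\in C_0^\infty(\R^n)$. Since $T_of$ is smooth and $\Delta_gT_of=T_o\Delta f$, the function $d_o^2$ is smooth and $d_o\Delta_gd_o=n-1$. In particular, $o$ is a pole and $M$ is diffeomorphic to $\R^n$.

\smallskip
(d) The constants $\eps$ in Theorems \ref{thm-main} and \ref{thm-local} come from compactness arguments, and we have no explicit values for them. The proof also depends on the linearity of $L$ and on the exponent $2$. We do not know whether Theorem \ref{thm-main} holds for all the inequalities $\|u\|_{np/(n-sp)}\le C\|L^{s/2}u\|_p$ with $1<p<n/s$, or whether it has an analogue on Finsler manifolds.

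\end{document}
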